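\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thm*}{Theorem}
\newtheorem*{prop*}{Proposition}
\newtheorem*{lem*}{Lemma}
\newtheorem*{cor*}{Corollary}
\theoremstyle{definition}
\newtheorem*{dfn*}{Definition}
\newtheorem*{ex*}{Example}
\numberwithin{equation}{subsection}
\newcommand{\mc}{\mathcal}
\newcommand{\mb}{\mathbb}
\newcommand{\mr}{\mathrm}
\newcommand{\ol}{\overline}
\newcommand{\wt}{\widetilde}
\newcommand{\F}{\mc{F}}
\newcommand{\G}{\mc{G}}
\newcommand{\N}{\mc{N}}
\newcommand{\OO}{\mc{O}}
\newcommand{\PP}{\mb{P}}
\newcommand{\Gm}{\mb{G}_{\mr{m}}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\CC}{\mr{CC}}
\newcommand{\CH}{\mr{CH}}
\newcommand{\spe}{\operatorname{sp}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\totdim}{\operatorname{totdim}}

\begin{document}
\title{Specialization of characteristic cycles\\ and Grothendieck's Riemann--Roch problem}
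\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Introduction}
Over the complex numbers, the characteristic cycle of a constructible sheaf commutes with nearby cycles \cite{Gi,Sab}. The Chern classes extracted from it commute with specialization \cite{V1} and with proper pushforward \cite{M}. Grothendieck asked for such Chern classes for \'etale sheaves in every characteristic \cite{Gr}. The work of Beilinson \cite{B} and Saito \cite{S3} provides a characteristic cycle in characteristic $p$, and hence a candidate. However, the cycle does not commute with nearby cycles \cite[2.3.2]{S5}, and the classes do not commute with pushforward \cite[\S6]{S3}. Abe \cite{A} proved that, after inverting $p$, the class of dimension $0$ has both compatibilities when everything is defined over a field of characteristic $p$. In this paper we determine what happens to the cycle itself, to the classes of positive dimension, and in the passage from characteristic $0$ to characteristic $p$.

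Let $\OO$ be a complete discrete valuation ring with algebraically closed residue field $k$ of characteristic $p>0$. Its fraction field $K$ may have characteristic $0$ or $p$. Let $\Lambda$ be a finite field of characteristic $\neq p$, and put
\[
 e:=[\Lambda(\mu_p):\Lambda].
\]
This divides $p-1$, with equality if $\Lambda=\mb{F}_\ell$ for a primitive root $\ell$ modulo $p$. We write $\Psi$ for nearby cycles and $\spe$ for specialization of cycles. The group $\Gm$ acts on cotangent bundles by scaling, and $t$ denotes the equivariant parameter.

\begin{thmA}
 Let $X$ be a smooth quasi-projective $\OO$-scheme of relative dimension $n$, and let $F\in D^{\mr b}_{\mr c}(X_{\ol K},\Lambda)$. There is a closed conic subset $C\subset T^*X_k$ of dimension $\leq n+1$, lying over the closure of the support of $F$ and supporting both $\spe\CC(F)$ and $\CC(\Psi F)$, such that
 \[
  \spe\CC(F)-\CC(\Psi F)=t\cdot\sum_\alpha r_\alpha[C_\alpha]\qquad\text{in }\CH^{\Gm}_n(C)[1/p].
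 \]
 Here $C_\alpha$ runs over the components of $C$ of dimension $n+1$, and $r_\alpha\in e\cdot\mb{Z}[1/p]$. If $F$ is perverse, every $r_\alpha$ is positive.
\end{thmA}

Forgetting the action, the two cycles are rationally equivalent in $C$ up to $p$-power torsion. The numbers $r_\alpha$ are ranks of totally wild vanishing cycles, divided by powers of $p$ (cf.\ \ref{main}). For example, let $K=k((\pi))$ with $p\neq2$, and let $F$ be the Artin--Schreier sheaf $\mc{L}(x^2/\pi)[1]$ on $\mb{A}^1$. Then $\spe\CC(F)$ is the zero section $\{\xi=0\}$ and $\CC(\Psi F)$ is the fiber $\{x=0\}$. Their difference is the divisor of $\xi/x$, which is homogeneous of degree $1$ on $C=T^*\mb{A}^1$.

For a complex $F$ on a quasi-projective scheme $X$, let $c(F)=\sum c_i(F)$, with $c_i(F)\in\CH_i(X)$, be the total class defined by $\CC(F)$ (cf.\ \ref{defchern}). In characteristic $0$ it is MacPherson's class. For $X$ over $k$, put
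\[
 \ol{\CH}_*(X):=\CH_0(X)[1/p]\oplus\bigoplus_{i>0}\CH_i(X)/e.
\]

\begin{thmB}
 \begin{enumerate}
  \item For any quasi-projective $\OO$-scheme $X$ and any complex $F$ on $X_{\ol K}$, we have $\spe c(F)=c(\Psi F)$ in $\ol{\CH}_*(X_k)$.
  \item For any proper morphism $f\colon X\to Y$ of quasi-projective $k$-schemes and any complex $F$ on $X$, we have $f_*c(F)=c(\mr{R}f_*F)$ in $\ol{\CH}_*(Y)$.
  \item The modulus $e$ is optimal. For $i>0$, a theory of Chern classes with values in $\CH_i/m$ which commutes with proper pushforward exists if and only if $m$ divides $e$ (see \ref{optimal} for the axioms).
 \end{enumerate}
\end{thmB}

Thus Saito's characteristic class of $\Psi F$ is, up to $p$-power torsion, the reduction of MacPherson's zero-cycle class of $F$, and Grothendieck's formula holds exactly modulo $e$ in positive dimension.

The dimension $0$ part of (2) is due to Abe \cite{A}; see also \cite{UYZ} over finite fields. The dimension $0$ part of (1) over a curve in characteristic $p$ is also in \cite{A}, whose method rests on Artin--Schreier sheaves. Our proofs do not use \cite{A}. For $n=1$, Theorem A amounts to the formula of Deligne and Kato \cite{L,K1,K2}, in the form given by Hu \cite{H}, and that formula is our main input. We point out the limits of the results: the residue field is algebraically closed, the schemes are quasi-projective, $p$ is inverted in dimension $0$, and we do not refine the pushforward formula with microlocal supports of \cite{A}.

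\subsection{}
We describe the proof of Theorem A. Embed $X$ in a projective space $\PP$, and consider the family of hyperplane sections over the dual space $\PP^\vee$. The generic point of $\PP^\vee_k$ has codimension $1$ in $\PP^\vee$, so the family has vanishing cycles there. They are totally wild, which makes their ranks divisible by $e$. We show that they are supported at finitely many points, and these points sweep out the cones $C_\alpha$.

The product of the refined Swan conductors of these vanishing cycles is a symmetric differential form on a cover of $\PP^\vee_k$. We restrict it to curves in $\PP^\vee$ and apply the Deligne--Kato formula twice. The first application shows that the form is a rational section of a power of the tautological line bundle. The second shows that its divisor is the difference of the two characteristic cycles.

\subsection{}
Theorem B (1) follows by intersecting with the zero section. For (2), the essential case is the projection $\PP^1\times Y\to Y$. We degenerate the sheaf by rescaling $\PP^1$, as in Verdier's specialization \cite{V2}. By (1), neither side of the formula changes, and the limit is a combination of external products.

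\bigskip
In \S\ref{sec1} we collect the results that we use. In \S\ref{sec2} we construct $C$ and bound its dimension. Theorem A is proved in \S\ref{sec3}, and Theorem B in \S\ref{sec4}.

\subsection*{Notations and conventions}
\begin{itemize}
 \item We put $S:=\mr{Spec}(\OO)$, and $\pi$ is a uniformizer. We fix an algebraic closure $\ol K$, with ring of integers $\ol\OO$. To {\em enlarge $K$} is to replace it by a finite extension.
 \item A {\em complex} is an object of $D^{\mr b}_{\mr c}(-,\Lambda)$. Pullbacks of complexes are often left implicit. We abbreviate ``universally locally acyclic'' to ULA.
 \item We put $\totdim:=\dim+\mr{Sw}$. On complexes, $\dim$ and $\totdim$ are alternating sums.
 \item Equivariant Chow groups are those of \cite{EG}. We normalize $t$ so that the origin of $\mb{A}^1$, with the standard action, has class $t\cdot[\mb{A}^1]$.
\end{itemize}

\section{Preliminary --- Nearby cycles and refined Swan conductors}
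\label{sec1}

\subsection{}
\label{ula}
We use the following facts.
\begin{enumerate}
 \item The ULA property is stable under base change, smooth pullback and proper pushforward. If $Y\to U$ is ULA for a complex and $U\to V$ is smooth, then $Y\to V$ is ULA for it \cite[Appendice]{D}.
 \item For morphisms of finite type between noetherian schemes, local acyclicity implies ULA (Gabber, \cite[6.6]{LZ}). The ULA property can be checked after a finite surjective base change, and it spreads out from a filtered limit of affine bases \cite[\S3]{HS}.
 \item Nearby cycles commute with surjective base change of strictly henselian traits \cite[3.7]{D}.
 \item Let $Y$ be separated of finite type over $S$, and let $j\colon Y_{\ol K}\to Y_{\ol\OO}$. Then $\mr{R}j_*$ is an equivalence from complexes on $Y_{\ol K}$ to complexes on $Y_{\ol\OO}$ which are ULA over $\ol\OO$ \cite[4.1]{HS}.
\end{enumerate}
We put $\Psi F:=(\mr{R}j_*F)|_{Y_k}$. After enlarging $K$, any $F$ on $Y_{\ol K}$ thus extends to a complex $\F$ on $Y$ which is ULA over $S$, and $\F_k=\Psi F$.

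\subsection{}
\label{gauss}
For a strictly henselian trait $D$, let $I_D$ be the absolute Galois group of its function field, and let $\Psi_D$, $\Phi_D$ be the nearby and vanishing cycle functors over $D$. Let $T$ be smooth over a strictly henselian trait $D_0$ of residue characteristic $p$. A {\em Gauss trait} of $T$ is its strict localization $D$ at a generic point of the special fiber. We put $J(D/D_0):=\mr{Ker}(I_D\to I_{D_0})$.

\begin{lem*}
 \begin{enumerate}
  \item The map $I_D\to I_{D_0}$ is surjective, and $J:=J(D/D_0)$ is a pro-$p$ group. For $Y\to T$ of finite type and a complex $\G$ on $Y$, we have $\mc{H}^i\Psi_{D_0}\G=(\mc{H}^i\Psi_D\G)^J$ on the closed fiber of $Y\times_TD$. If $\G$ is locally acyclic over $D_0$, then on this fiber
  \[
   \mc{H}^i\Psi_D\G=\mc{H}^i\G\oplus\mc{H}^i\Phi_D\G,\qquad(\mc{H}^i\Phi_D\G)^J=0.
  \]
  \item Let $D_2$ be a Gauss trait of $T\times_{D_0}T$ mapping to $D$ under both projections. Then $I_{D_2}\to I_D\times_{I_{D_0}}I_D$ is surjective.
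 \end{enumerate}
\end{lem*}
\begin{proof}
 The first claim is Deligne's \cite[3.4]{D}. For a finite separable extension of traits $D_1\to D_0$, the scheme $D\times_{D_0}D_1$ is local and regular. Hence the geometric generic fiber of $D\to D_0$ is the spectrum of a field, with Galois group $J$. The two traits have a common uniformizer, so $J$ is pro-$p$. The Hochschild--Serre spectral sequence gives the rest.

 For the second claim, let $J'$ be the kernel of the second projection $I_{D_2}\to I_D$. We must show that the first projection maps $J'$ onto $J$. Let $W$ be the regular representation of a finite quotient of $I_D$. It extends to a sheaf on the generic fiber of an \'etale neighborhood in $T$. By the first claim, the stalk of its nearby cycles over $D_0$ is $W^J$, and after the base change $D\to D_0$ it is $W^{J'}$. These agree by \ref{ula} (3), so $J$ and $J'$ have the same image in the finite quotient.
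\end{proof}

\subsection{}
\label{rsw}
Let $M$ be a complete discrete valuation field whose residue field $\kappa$ is separable algebraic over a finitely generated extension of a perfect field of characteristic $p$. Let $G_M^r$ be the logarithmic ramification filtration of \cite{AS1}. For rational $r>0$, the group $\mr{Gr}^rG_M=G_M^r/G_M^{r+}$ is an $\mb{F}_p$-vector space, and there is a canonical injection
\[
 \mr{rsw}\colon\mr{Hom}(\mr{Gr}^rG_M,\mb{F}_p)\to\mr{Hom}_{\ol\kappa}\bigl(\mathfrak{m}^r_{\ol M}/\mathfrak{m}^{r+}_{\ol M},\ \Omega_\kappa(\log)\otimes\ol\kappa\bigr)
\]
by \cite[Thm 1.24]{S1} and \cite[Thm 2]{S2}. It is functorial. Namely, let $M\to M'$ be an extension of such fields, of ramification index $\nu$. Then $G_{M'}^{\nu r}$ maps into $G_M^r$ \cite[3.15]{AS1}, and for a character $\chi$ of $\mr{Gr}^rG_M$, the element $\mr{rsw}(\chi|_{\mr{Gr}^{\nu r}G_{M'}})$ is the image of $\mr{rsw}(\chi)$. This comes from the construction \cite[\S5]{AS2}; compare \cite[1.22]{S1} and \cite[\S3]{S2}. Indeed, $\mr{rsw}$ is read from a torsor on the dual of $\Omega_\kappa(\log)$, built from an embedding of the rings of integers into log smooth schemes. Embeddings for $M$ and $M'$ can be linked by a morphism, which gives a map of torsors over the dual of $\Omega_\kappa(\log)\to\Omega_{\kappa'}(\log)$.

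Now assume that $M$ is an extension of $K$ with uniformizer $\pi$. Fix roots $\pi^r\in\ol K$ and an embedding $\mb{F}_p\subset\Lambda(\mu_p)^\times$. A representation $W$ of the inertia group of $M$ decomposes over $\Lambda(\mu_p)$ into its tame part and subspaces $W_\chi$. Here $\chi$ is a non-trivial character of some $\mr{Gr}^rG_M$, through which $G_M^r$ acts on $W_\chi$. We call $r$ a {\em slope} and $\omega_\chi:=\mr{rsw}(\chi)(\pi^r)$ a {\em form} of $W$, and we put
\[
 \omega(W):=\prod_\chi\omega_\chi^{\dim W_\chi}\in\mr{Sym}\bigl(\Omega_\kappa(\log)\otimes\ol\kappa\bigr).
\]
For a complex, we take the alternating product over its cohomology groups. Functoriality has the following consequence:
\begin{quote}
 $(*)$ If every form of $W$ has non-zero image in $\Omega_{\kappa'}(\log)\otimes\ol{\kappa'}$, then these images are the forms of $W|_{M'}$, and $\omega(W|_{M'})$ is the image of $\omega(W)$.
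\end{quote}
When $K$ is extended along with $M$, this holds up to non-zero constants, which will not matter.

\subsection{}
\label{stable}
Let $M$ be the completed function field of a smooth $S$-scheme at a generic point of the special fiber.

\begin{lem*}
 Let $W$ be a finite dimensional continuous representation of $G_M$. After enlarging $K$, the slopes of $W$ are integers and its forms lie in $\Omega_\kappa\otimes\ol\kappa$.
\end{lem*}
\begin{proof}
 Let $G=\mr{Gal}(L/M)$ be a finite quotient through which $G_M$ acts. By Epp's theorem \cite{E}, we may assume that $\pi$ is a uniformizer of $L$. Let $K_1/K$ be of degree $\nu$. Then $\OO_L\otimes_\OO\OO_{K_1}$ is an Eisenstein extension of $\OO_L$, hence a discrete valuation ring. So passing to $K_1$ changes neither $G$ nor its non-logarithmic filtration $G^r_{\mr{nl}}$, provided that we divide the indices by $\nu$. With the same scaling, the logarithmic filtration $G^r_{K_1}$ satisfies
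 \[
  G_{\mr{nl}}^{r+1/\nu}\subset G^r_{K_1}\subset G^r_{\mr{nl}},
 \]
 and it can only decrease as $K_1$ grows \cite[3.15]{AS1}. Therefore $G^{r+}_{K_1}=G^{r+}_{\mr{nl}}$ for all $r$ and $K_1$, and the characters occurring in $W$ do not depend on $K_1$.

 Take $\nu$ divisible by $p$ and by the denominators of the slopes. The new slopes are integers. The new forms are the images of the old ones, and $\mr{d}\log\pi$ has image $0$.
\end{proof}

\subsection{}
\label{DK}
Let $\Gamma$ be the strict localization of $\mb{A}^1_S=\mr{Spec}(\OO[\tau])$ at the origin $0$ of the special fiber, and let $\pp$ be the generic point of $\Gamma_k$. The valuation $\ord$ of $\kappa(\pp)$ with $\ord\tau=1$ extends uniquely to the algebraic closure, and we put $\ord(f\,\mr{d}\tau^m):=\ord f$. For a complex $\mc{M}$ on a smooth curve over an algebraically closed field, or on a localization of one, let $a_u(\mc{M})$ be the total dimension of the cone of the map from the stalk at a closed point $u$ to the generic stalk.

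\begin{thm*}[Deligne, Kato, Hu {\cite[Thm 11.9]{H}}]
 Let $\mc{M}$ be a complex on $\Gamma$. Let $W$ be its generic stalk, with the action of the decomposition group at $\pp$, and let $I$ be the inertia group. After enlarging $K$, the group $I$ acts through a $p$-group, the forms of $W$ are multiples of $\mr{d}\tau$, and
 \[
  \dim\mr{R}\Gamma(\Gamma_{\ol K},\mc{M})=\totdim(W^I)-\ord\omega(W)-\sum_{u\in\Gamma(\ol K)}a_u(\mc{M}).
 \]
 Here $W^I$ is regarded as a representation of the Galois group of $\kappa(\pp)$.
\end{thm*}
The reference treats the extension by zero of a locally constant sheaf. The general case follows by additivity, since the formula is clear for sheaves which vanish generically.

\subsection{}
\label{cc}
Let $X$ be smooth of dimension $n$ over an algebraically closed field. The singular support $\mr{SS}(F)\subset T^*X$ is closed, conic and of pure dimension $n$ \cite{B}. The cycle $\CC(F)$ is supported on it and is characterized by the Milnor formula \cite[Thm 5.9]{S3}
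\begin{equation}
 \label{milnor}
 -\totdim\phi_y(F,g)=(\CC(F),\mr{d}g)_y.
\end{equation}
Here $g$ is an \'etale local function such that $\mr{d}g$ meets $\mr{SS}(F)$ at most above the point $y$, and $\phi_y$ is the stalk of its vanishing cycles. Both $\mr{SS}$ and $\CC$ are compatible with extensions of the base field and of $\Lambda$.

To specialize a closed subset or a cycle over $\ol K$, we define it over a finite extension of $K$, take its closure, and restrict to the special fiber. This is compatible with intersection products \cite[20.3]{F}.

\section{Singular support along the special fiber}
\label{sec2}
Hu and Yang \cite{HY} constructed a relative singular support over a dense open subset of the base. We need one at the closed point of $S$, together with a bound on its dimension. The arguments of \ref{radon} and \ref{dimbound} adapt those of Beilinson \cite{B}. For other singular supports in mixed characteristic, which we do not use, see \cite{S6} and \cite{X}.

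\subsection{}
\label{regular}
Let $X$ be smooth over $S$, and let $\F$ be a complex on $X$ which is ULA over $S$.

\begin{dfn*}
 A covector $\xi\in T^*_xX_k$ at $x\in X(k)$ is {\em regular} for $\F$ if the following holds. For every $m\geq0$ and every function $f$ on a neighborhood $U$ of $(x,0)$ in $X\times\mb{A}^m$ with $\mr{d}_Xf(x,0)=\xi$, the morphism $(f,\mr{pr}_2)\colon U\to\mb{A}^1_S\times_S\mb{A}^m_S$ is ULA for $\F$ near $(x,0)$. We denote by $C(\F)$ the set of covectors which are not regular.
\end{dfn*}
This set is conic, and it is local on $X$. Taking $f=0$, we see that the zero covector is regular exactly at the points outside the closed support of $\F$. Let $i\colon X\to P$ be a closed immersion into a smooth $S$-scheme. A covector of $P_k$ at a point of $X$ is regular for $i_*\F$ if and only if its restriction is regular for $\F$. Indeed, a function extends locally from $X$ to $P$ with any prescribed extension of its differential at a point.

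\subsection{}
\label{radon}
Let $\PP=\PP^N_S$ with $N\geq2$, and let $Q\subset\PP\times_S\PP^\vee$ be the universal hyperplane, with projections $\mr{pr}\colon Q\to\PP$ and $q\colon Q\to\PP^\vee$. Its conormal bundle $\N=\OO(-1,-1)$ is a subbundle of both $\mr{pr}^*\Omega_{\PP/S}$ and $q^*\Omega_{\PP^\vee/S}$. The first inclusion identifies $Q$ with the space of lines in $T^*(\PP/S)$. For a complex $\F$ on $\PP$, let $E(\F)\subset Q$ be the complement of the largest open subset on which $q$ is ULA for $\F$.

\begin{prop*}
 Assume that $\F$ is ULA over $S$. A non-zero covector is regular for $\F$ if and only if its class in $Q(k)$ lies outside $E(\F)$. In particular, $C(\F)$ is closed.
\end{prop*}
\begin{proof}
 Choose affine coordinates in which the covector is $\mr{d}x_1$. Near its class, $q$ is the morphism $(x,a)\mapsto(x_1+\sum_{j>1}a_jx_j,a)$. This proves the ``only if'' part.

 For a complex $\G$ on $\PP^\vee$ which is ULA over $S$, define $E^\vee(\G)\subset Q$ by exchanging the roles of $\PP$ and $\PP^\vee$. We claim that a non-zero covector with class outside $E^\vee(\G)$ is regular for $R^\vee\G:=\mr{Rpr}_*q^*\G$. Take $U$ and $f$ as in the definition. After shrinking $U$, we may assume that $\mr{d}_{\PP}f$ is nowhere zero and that its class avoids $E^\vee(\G)$. Then $g=(f,\mr{pr}_2)$ is smooth. Put $Q_U:=Q\times_\PP U$. By properness, it suffices to show that $Q_U\to U\to\mb{A}^{1+m}$ is ULA for $\G$.

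 Outside the preimage of $E^\vee(\G)$, the first arrow is ULA and the second is smooth. At a point $(u,h)$ of this preimage, $\mr{d}_\PP f(u)$ is not conormal to the hyperplane $h$. So $Q_U\to\PP^\vee\times\mb{A}^{1+m}$ is smooth there, and we conclude because $\G$ is ULA over $S$. The claim is proved.

 Put $R\F:=\mr{R}q_*\mr{pr}^*\F$, which is ULA over $S$. The fibers of $Q\times_{\PP^\vee}Q\to\PP\times_S\PP$ are $\PP^{N-1}$ on the diagonal and $\PP^{N-2}$ elsewhere. Hence $R^\vee R\F$ differs from a shifted twist of $\F$ by a locally constant complex. By the claim, non-zero covectors with class outside $E^\vee(R\F)$ are regular for $\F$. In particular $E(\F)_k\subset E^\vee(R\F)_k$. By symmetry, $E^\vee(R\F)_k\subset E(R^\vee R\F)_k=E(\F)_k$. The two sets are therefore equal, and the proposition follows.
\end{proof}

\subsection{}
\label{finite}
Let $\zeta$ be the generic point of $\PP^\vee_k$, and let $D$ be the Gauss trait of $\PP^\vee$ at $\zeta$. Put $\Phi:=\Phi_D(\mr{pr}^*\F)$, a complex on the hyperplane $Q_{\ol\zeta}$.

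\begin{prop*}
 Assume that $\F$ is ULA over $S$. The support of $\Phi$ is finite, and its image in $Q$ is the fiber of $E(\F)$ over $\zeta$.
\end{prop*}
\begin{proof}
 Let $T$ be the $S$-scheme of pairs of independent linear forms $(h,h')$, and let $A\subset\PP\times_ST$ be defined by $h=h'=0$. Let $D'$ be the Gauss trait of $T$, and put $J':=J(D'/S)$. The sheaf $\mc{V}:=\bigoplus_i\mc{H}^i\Psi_{D'}(\F|_A)$ is constructible, so $J'$ acts on it through a finite quotient.

 For $\lambda\in\OO$, the morphism $T\to\PP^\vee$ given by $h+\lambda h'$ is smooth, and so is the induced morphism $A\to Q$. Let $J_\lambda\subset J'$ be the kernel of the resulting map $I_{D'}\to I_D$. By Lemma \ref{gauss} (1) and smooth base change,
 \[
  \mc{V}^{J_\lambda}/\mc{V}^{J'}=\bigoplus_i\mc{H}^i\Phi\,|_{\{h'=0\}}.
 \]
 If $\lambda$ and $\mu$ have different residues, the two morphisms combine to a smooth morphism $T\to\PP^\vee\times_S\PP^\vee$. Lemma \ref{gauss} then shows that $I_{D'}\to I_D\times_{I_S}I_D$ is surjective, whence $J_\lambda J_\mu=J'$.

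 Since $k$ is infinite, we can choose such $\lambda$ and $\mu$ for which $J_\lambda$ and $J_\mu$ have the same image in the finite quotient. This image is then the whole quotient, and so $\Phi$ vanishes on $\{h'=0\}$. The hyperplane $h'$ is generic over the field of definition of $\Phi$, so it meets every constructible subset of positive dimension defined over that field. Thus the support of $\Phi$ is finite.

 Away from this support, $q$ is locally acyclic over the local ring of $\zeta$. By \ref{ula} (2), it is ULA on a neighborhood of each such point of $Q_\zeta$. The opposite inclusion is clear.
\end{proof}

\subsection{}
\label{dimbound}
We now fix the setting for the rest of this section and for \S\ref{sec3}. Let $X$ and $F$ be as in Theorem A. Choose an immersion $X\to\PP=\PP^N_S$ which is an immersion into a projective space of positive dimension followed by the Veronese embedding of degree $5$. Then $N>n$, and linear forms separate $1$-jets at any three distinct points of $X_k$.

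Extend $F$ by zero to $\PP_{\ol K}$ and then, after enlarging $K$, to a complex $\F$ on $\PP$ which is ULA over $S$. On an open subscheme of $\PP$ in which $X$ is closed, $\F$ is supported on $X$. We put $C:=C(\F|_X)$.

For a conic subset $B\subset T^*X_k$, put
\[
 \wt B:=\{(x,h)\mid x\in X_k,\ h(x)=0,\ \mr{d}h(x)\in B\}\subset Q\times_\PP X_k.
\]
If $B$ is closed and irreducible, so is $\wt B$, and $\dim\wt B=\dim B+N-n-1$. We extend this operation linearly to conic cycles. By \ref{regular} and \ref{radon}, the set $C$ is closed and
\[
 E:=\wt C=E(\F)\times_\PP X_k.
\]
These sets do not change when $K$ is enlarged, by \ref{ula} (2). Over a field, the analogue of $E(\F)$ is the projectivized singular support \cite[\S3]{B}. Since the ULA property is stable under base change, $C$ contains $\mr{SS}(\Psi F)$ and $\spe\mr{SS}(F)$.

\begin{cor*}
 We have $\dim C\leq n+1$. The locus where $q\colon E\to\PP^\vee_k$ is not quasi-finite has dimension $\leq N-2$.
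\end{cor*}
\begin{proof}
 Let $B$ be a component of $C$, and put $b:=\dim\wt B$. By the separation of jets, the triples of distinct points of $\wt B$ with the same image under $q$ form a scheme of dimension $\leq3b-2N$. Hence any irreducible closed $Z\subset\wt B$ whose general fiber over $q(Z)$ has dimension $d\geq1$ satisfies
 \[
  \dim Z+2d\leq3b-2N.
 \]
 Suppose that $b>N$. Taking $Z=\wt B$ gives $d\leq b-N$, so $\wt B$ dominates $\PP^\vee_k$ with infinite generic fiber. This contradicts Proposition \ref{finite}. Thus $b\leq N$, which is the first claim. For the second, take for $Z$ a component of the locus where $q|_{\wt B}$ is not quasi-finite.
\end{proof}

\section{Specialization of characteristic cycles}
\label{sec3}

\subsection{}
\label{main}
Let $C_\alpha$ be the components of $C$ of dimension $n+1$, and put $E_\alpha:=\wt{C_\alpha}$. By Corollary \ref{dimbound}, these are exactly the components of $E$ which dominate $\PP^\vee_k$, and they are generically finite over it. Put $\kappa:=k(\zeta)$, and let $d_\alpha$ be the inseparable degree of $k(E_\alpha)/\kappa$. Take a point $w\in E_\alpha(\ol\kappa)$ above $\zeta$, and put
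\[
 \rho_\alpha:=\dim\Phi_w,\qquad r_\alpha:=-\rho_\alpha/d_\alpha.
\]
These do not depend on $w$. The following is the precise form of Theorem A.

\begin{thm*}
 The cycle $\delta:=\spe\CC(F)-\CC(\Psi F)$ is equal to $t\cdot\sum r_\alpha[C_\alpha]$ in $\CH_n^{\Gm}(C)[1/p]$. Each $\rho_\alpha$ is divisible by $e$. If $F$ is perverse, then $r_\alpha>0$.
\end{thm*}
The proof is given in \ref{proofmain}, after three preparatory steps.

\subsection{}
\label{local}
We begin with a Milnor formula for the difference of the two cycles. Let $Y$ be smooth over $S$, and let $\G$ be a complex on $Y$ which is ULA over $S$. Let $g\colon Y\to\mb{A}^1_S$ be a function and $y\in Y(k)$ a point with $g(y)=0$. We assume:
\begin{itemize}
 \item $g$ is ULA for $\G$ outside a closed subscheme $Z$ which is quasi-finite over $\mb{A}^1_S$;
 \item the section $\mr{d}g$ of $T^*Y_k$ meets $\mr{SS}(\G_k)\cup\spe\mr{SS}(\G_{\ol K})$ at most above $y$.
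\end{itemize}
With the notation of \ref{DK}, let $\Sigma$ be the finite set of geometric points of the strict localization $Z_{(y)}$ above $\ol\pp$. For $w\in\Sigma$, let $\Phi'_w$ be the stalk at $w$ of the vanishing cycles of $\G$ over the Gauss trait $\Gamma_{(\ol\pp)}$.

\begin{prop*}
 After enlarging $K$, we have
 \[
  \bigl(\spe\CC(\G_{\ol K})-\CC(\G_k),\,\mr{d}g\bigr)_y=\sum_{w\in\Sigma}\ord\omega(\Phi'_w).
 \]
\end{prop*}
\begin{proof}
 Let $\mc{M}$ be the direct image of $\G$ under $Y_{(y)}\to\Gamma$. By \cite[Prop 2.8]{S3}, which rests on \cite{O}, it is constructible and its formation commutes with base change. Moreover, for a specialization $u'\rightsquigarrow u$ of geometric points of $\Gamma$, the cone of $\mc{M}_u\to\mc{M}_{u'}$ is the direct sum of the vanishing cycles of $g$ at the points of $Z_{(y)}$ above $u$. We compute the terms of Theorem \ref{DK} for $\mc{M}$.

 Since $\G$ is locally acyclic over $S$, we have $\mr{R}\Gamma(\Gamma_{\ol K},\mc{M})=\G_y=\mc{M}_0$.

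 The cone of $\mc{M}_{\ol\pp}\to W$ is $\bigoplus_{w\in\Sigma}\Phi'_w$. The pro-$p$ group $J(\Gamma_{(\ol\pp)}/S)$ acts trivially on $\mc{M}_{\ol\pp}$, and it has no invariants in the cohomology of $\Phi'_w$ by Lemma \ref{gauss}. So on cohomology, $W$ is the direct sum of these terms. It follows that $W^I=\mc{M}_{\ol\pp}$ and $\omega(W)=\prod_w\omega(\Phi'_w)$. Theorem \ref{DK} now reads
 \[
  \sum_{w\in\Sigma}\ord\omega(\Phi'_w)=a_0(\mc{M}|_{\Gamma_k})-\sum_{u\in\Gamma(\ol K)}a_u(\mc{M}).
 \]

 By (\ref{milnor}), we have $a_0(\mc{M}|_{\Gamma_k})=-(\CC(\G_k),\mr{d}g)_y$. The last sum equals $\sum_z\totdim\phi_z(\G_{\ol K},g)$, where $z$ runs over the points of $Y(\ol K)$ specializing to $y$. By the second assumption, only finitely many of them are characteristic points of $g$, and these are isolated. By (\ref{milnor}) and conservation of intersection numbers, the sum is $-(\spe\CC(\G_{\ol K}),\mr{d}g)_y$.
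\end{proof}

\subsection{}
\label{curves}
We return to the setting of \ref{main}. Let $M$ be the completed function field of $\PP^\vee$ at $\zeta$. The group $G_M$ acts on the cohomology of $\bigoplus_w\Phi_w$, where $w$ runs over the points of $E(\ol\kappa)$ above $\zeta$. We enlarge $K$ so that Lemma \ref{stable} holds for this representation. This changes neither $E$ nor $\rho_\alpha$.

By Lemma \ref{gauss}, $\Phi_w$ has no tame part. So for $w\in E_\alpha(\ol\kappa)$, the element $\omega(\Phi_w)$ is a product of integer powers of covectors in $\Omega_\kappa\otimes\ol\kappa$, of total degree $\rho_\alpha$. Since the slopes are integers, we have
\begin{equation}
 \label{galois}
 \omega(\Phi_{\sigma w})=\sigma\,\omega(\Phi_w)\qquad(\sigma\in G_M).
\end{equation}

We test these elements on curves. Let $k_1\supset k$ be algebraically closed, and let $z=(x,h)\in E(k_1)$ be a point at which $q|_E$ is quasi-finite. Let $v$ be a tangent vector of $\PP^\vee_{k_1}$ at $h$ with $\langle\N_z,v\rangle\neq0$. In a standard affine chart containing $h$, put
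\[
 \gamma(\tau):=h+v\tau+b_2\tau^2+b_3\tau^3,
\]
where the $2N$ coordinates of $b_2,b_3$ are independent variables. This curve is defined over an algebraic closure $k'$ of $k_1(b_2,b_3)$.

The matrix $\bigl(\begin{smallmatrix}\tau^2&\tau^3\\2\tau&3\tau^2\end{smallmatrix}\bigr)$ has determinant $\tau^4$. Hence the coordinates of $\gamma(\tau)$ and of its derivative $\gamma'(\tau)$ are algebraically independent over $k$. Let $\kappa'$ be the fraction field of the henselization of $k'[\tau]$ at $0$. It follows that $\gamma$ induces an embedding $\kappa\to\kappa'$, and that for any extension $\ol\kappa\to\ol{\kappa'}$ of it, the map
\begin{equation}
 \label{inj}
 \gamma^*\colon\Omega_\kappa\otimes\ol\kappa\to\ol{\kappa'}\,\mr{d}\tau
\end{equation}
is injective.

The point $\mr{Spec}(\ol{\kappa'})$ maps to the strict localization $(\PP^\vee_k)_{(h)}$. Let $\Sigma$ be the set of its liftings to $E_{(z)}$. We regard $\Sigma$ as a set of points of $E(\ol\kappa)$ above $\zeta$.

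\begin{lem*}
 The cycle $\wt\delta$ meets $\gamma$ properly at $z$, and the multiplicity of $\gamma^!\wt\delta$ at $(z,0)$ is $\sum_{w\in\Sigma}\ord\gamma^*\omega(\Phi_w)$.
\end{lem*}
\begin{proof}
 Let $\OO'\supset\OO$ be a complete discrete valuation ring with uniformizer $\pi$ and residue field $k'$, and lift the coefficients of $\gamma$ to $\OO'$. Let $Y\subset X\times_S\mb{A}^1_{\OO'}$ be the pullback of the universal hyperplane section along $\gamma$, and put $g:=\tau$ and $y:=(x,0)$.

 The condition on $v$ says that the $\tau$-derivative of the equation of $Y$ is a unit at $y$. So near $y$, the scheme $Y$ is \'etale over $X_{\OO'}$, and $\mr{d}g$ is a unit multiple of the differential of this equation in the direction of $X$. Consequently, for a conic subset or cycle $B$, intersecting $B$ with $\mr{d}g$ is the same as pulling back $\wt B$ along $\gamma$.

 We check the assumptions of \ref{local} near $y$. The first holds with $Z$ the pullback of $E(\F)$. For the second, let $B:=\mr{SS}(\Psi F)\cup\spe\mr{SS}(F)$. Then $\wt B\subset E$ has dimension $\leq N-1$, so it does not dominate $\PP^\vee_k$. Its pullback therefore lies over finitely many values of $\tau$, and it is quasi-finite over $\mb{A}^1$ at $y$, as required.

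 By \ref{ula} (3), $\Phi'_w$ is the restriction of $\Phi_w$ to the inertia group of the Gauss trait of $\mb{A}^1_{\OO'}$. By (\ref{inj}) and \ref{rsw} $(*)$, we have $\omega(\Phi'_w)=\gamma^*\omega(\Phi_w)$ up to a constant, and this persists over finite extensions of $\OO'$. Now apply Proposition \ref{local}.
\end{proof}

\subsection{}
\label{direction}
The first application of the lemma determines the direction of $\omega(\Phi_w)$.

\begin{lem*}
 For $w\in E_\alpha(\ol\kappa)$ above $\zeta$, the element $\omega(\Phi_w)$ lies in $\N_w^{\otimes\rho_\alpha}$.
\end{lem*}
\begin{proof}
 Write $\omega(\Phi_w)$ as a constant times $\prod_j\theta_j^{m_j}$, where the covectors $\theta_j$ are pairwise non-proportional and $m_j\neq0$. Suppose that $\theta_1\notin\N_w$. Apply \ref{curves} with $k_1=\ol\kappa$ and $z=w$. Choose $v$ to be killed by $\theta_1$, but not by $\N_w$ or by any other $\theta_j$.

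 Here $(\PP^\vee_k)_{(h)}=\mr{Spec}(\kappa^{\mr{sep}})$, and $\gamma$ maps $\kappa^{\mr{sep}}$ into the henselization of $k'[\tau]$. Use the embedding $\ol\kappa\to\ol{\kappa'}$ extending this map. Then $\Sigma=\{w\}$. Elements of $\ol\kappa$ are sent to integral elements, whose values at $\tau=0$ are given by the inclusion $\ol\kappa\subset k'$. Hence $\ord\gamma^*\theta_j=0$ for $j\neq1$, while $\ord\gamma^*\theta_1$ is positive, and finite by (\ref{inj}). So $\ord\gamma^*\omega(\Phi_w)\neq0$.

 On the other hand, $z$ lies over the generic point of $E_\alpha$, which is outside the support of the $(N-1)$-cycle $\wt\delta$. This contradicts Lemma \ref{curves}.
\end{proof}

By (\ref{galois}), $\omega(\Phi_w)$ is invariant under $\mr{Aut}(\ol\kappa/k(E_\alpha))$. So it comes from a non-zero rational section $\varphi_\alpha$ of $\N^{\otimes\rho_\alpha}$ defined over the perfect closure of $k(E_\alpha)$, and $\varphi_\alpha$ is independent of $w$. Some $p$-power of $\varphi_\alpha$ is a rational section on $E_\alpha$. Thus $\mr{div}(\varphi_\alpha)$ is a cycle with coefficients in $\mb{Z}[1/p]$, of class $\rho_\alpha\,c_1(\N)\cap[E_\alpha]$.

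\subsection{Proof of Theorem \ref{main}}
\label{proofmain}
We first prove the equality of cycles on $E$
\begin{equation}
 \label{cycles}
 \wt\delta=\sum_\alpha d_\alpha^{-1}\,\mr{div}(\varphi_\alpha).
\end{equation}
Let $Z\subset E$ be irreducible and closed of dimension $N-1$, and let $z=(x,h)$ be a geometric generic point of $Z$. By Corollary \ref{dimbound}, $q|_E$ is quasi-finite at $z$. So the closure $\Delta$ of $q(Z)$ is a divisor. Let $d_Z$ be the inseparable degree of $k(Z)/k(\Delta)$. Apply Lemma \ref{curves} with a vector $v$ transversal to $\Delta$. By the projection formula, the multiplicity in that lemma is $d_Z$ times the coefficient of $Z$ in $\wt\delta$.

Let $R$ be the ring of $(\PP^\vee_k)_{(h)}$. It is a discrete valuation ring, and $\ord$ restricts to its normalized valuation by transversality. For each $E_\alpha\supset Z$, the ring $R_\alpha$ of $(E_\alpha)_{(z)}$ is local, finite and flat over $R$, with residue extension of degree $d_Z$. The set $\Sigma$ is the disjoint union of the sets $\Sigma_\alpha:=\mr{Hom}_R(R_\alpha,\ol{\kappa'})$.

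Trivialize $\N$ near $z$, so that $\varphi_\alpha$ becomes a function. The generator pulls back to a unit multiple of $\mr{d}\tau$ because $\langle\N_z,v\rangle\neq0$. Therefore
\[
 d_\alpha\sum_{w\in\Sigma_\alpha}\ord\gamma^*\omega(\Phi_w)
 =d_\alpha\sum_{w\in\Sigma_\alpha}\ord w(\varphi_\alpha)
 =\ord\mr{Norm}_{R_\alpha/R}(\varphi_\alpha)
 =d_Z\ord_Z(\varphi_\alpha).
\]
The last equality is \cite[A.3]{F}, applied to a $p$-power of $\varphi_\alpha$. Dividing by $d_\alpha d_Z$ and summing over $\alpha$, we see that $Z$ has the same coefficient on both sides of (\ref{cycles}).

It follows that $\wt\delta=c_1(\N^{-1})\cap\sum r_\alpha[E_\alpha]$ in $\CH_{N-1}(E)[1/p]$. Let $C^\sharp$ be the preimage of $C$ in $T^*\PP_k|_{X_k}$. It is an equivariant affine bundle over $C$, its zero section has dimension $\leq n<N$, and the quotient of the complement of the zero section by $\Gm$ is $E$. So we have isomorphisms
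\[
 \CH_n^{\Gm}(C)\cong\CH_N^{\Gm}(C^\sharp)\cong\CH_{N-1}(E).
\]
They send $\delta$ to $\wt\delta$ and $t\cdot[C_\alpha]$ to $c_1(\N^{-1})\cap[E_\alpha]$. This proves the formula.

By Lemma \ref{gauss}, each $\mc{H}^i\Phi_w$ is a sum of non-trivial simple representations of a $p$-group. On such a representation, some central element of the image acts with order $p$ and without fixed vectors. This makes it a vector space over $\Lambda(\mu_p)$, so $e$ divides $\rho_\alpha$.

Finally, let $F$ be perverse. Its restriction to the generic hyperplane section, shifted by $[-1]$, is perverse, and so are the nearby cycles of this restriction. Over $X$, the complex $\Phi[-1]$ is a direct summand of these nearby cycles and has finite support. Thus $\Phi_w$ is concentrated in degree $-1$. It is non-zero by Proposition \ref{finite}, and so $r_\alpha>0$.
\qed

\subsection{}
For a perverse sheaf, a single Euler characteristic decides whether the formula of characteristic $0$ survives. Let $H$ and $H_0$ be the geometric generic hyperplane sections of $X_{\ol K}$ and $X_k$, for the immersion of \ref{dimbound}.

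\begin{cor*}
 Assume that $X$ is projective and $F$ is perverse. The following are equivalent:
 \begin{enumerate}
  \item $\CC(\Psi F)=\spe\CC(F)$ as cycles;
  \item $\dim C\leq n$;
  \item $\chi(H,F)=\chi(H_0,\Psi F)$.
 \end{enumerate}
 They hold whenever $\dim\mr{H}^{-1}(H,F)<e$.
\end{cor*}
\begin{proof}
 Since $\N^{-1}$ is ample and all $r_\alpha$ are positive, (\ref{cycles}) shows that $\delta=0$ if and only if there is no $C_\alpha$. By proper base change and Lemma \ref{gauss}, we have $\mr{H}^i(H,F)=\mr{H}^i(H_0,\Psi F)\oplus\bigoplus_w\mc{H}^i\Phi_w$. Each $\Phi_w$ lies in degree $-1$, where its dimension is a positive multiple of $e$. The remaining claims follow.
\end{proof}

\section{Chern classes and the Riemann--Roch formula}
\label{sec4}

\subsection{}
\label{defchern}
Let $X$ be quasi-projective over an algebraically closed field, and choose a closed immersion $\iota\colon X\to P$ into a smooth equidimensional scheme. The cycle $\CC(\iota_*F)$ is conic and lies over $X$. Its equivariant intersection with the zero section belongs to $\CH_0^{\Gm}(X)=\bigoplus_i\CH_i(X)\,t^i$. We define $c_i(F)$ by
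\[
 0^!\CC(\iota_*F)=\sum_ic_i(F)\,(-t)^i.
\]
Up to the signs $(-1)^i$, this is Saito's total characteristic class, which does not depend on $\iota$ \cite[\S6]{S3}. It is additive, and it commutes with restriction to open subschemes and with pushforward by closed immersions. If $X$ is smooth and $F$ is locally constant of rank $r$, then $c(F)=r\,c(T_X)\cap[X]$.

\subsection{Proof of Theorem B (1)}
Embed $X$ as a closed subscheme in an open subscheme of a projective space over $S$, and apply Theorem A to the direct image of $F$. The cone $C$ lies over $X_k$. Intersecting with the zero section, we get
\[
 \sum_i\bigl(\spe c_i(F)-c_i(\Psi F)\bigr)(-t)^i=t\cdot\sum_\alpha r_\alpha\,0^![C_\alpha]
\]
in $\bigoplus_i\CH_i(X_k)[1/p]\,t^i$. The right side has no constant term and is divisible by $e$. Since $p$ is invertible modulo $e$, the claim follows.
\qed

\begin{ex*}
 Let $K$ have characteristic $0$, and let $F$ be the Kummer sheaf on $\Gm$ attached to a character of order $p$ with values in $\Lambda(\mu_p)^\times$. Over $\Lambda$ it has rank $e$. The $p$-th power map of $\Gm$ is finite over $\OO$ and radicial over $k$, so $\Psi F=0$. Thus $\spe c_1(F)-c_1(\Psi F)=e\,[\Gm]$, and the modulus in Theorem B (1) cannot be improved.
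\end{ex*}

\subsection{}
We call a proper morphism {\em good} if Theorem B (2) holds for it and for every complex. Closed immersions are good, and so are composites of good morphisms.

\begin{lem*}
 The projection $f\colon\PP^1\times Y\to Y$ is good.
\end{lem*}
\begin{proof}
 Take $\OO=k[[\pi]]$, and let $a$ be the automorphism $(x,y)\mapsto(\pi x,y)$ of $(\PP^1\times Y)_{\ol K}$. For a complex $F$ on $\PP^1\times Y$, put $F':=\Psi(a^*F_{\ol K})$. By the projective bundle formula, $a$ acts trivially on Chow groups. So Theorem B (1) gives $c(F')=c(F)$ in $\ol{\CH}_*$. By proper base change, $\mr{R}f_*F'\cong\mr{R}f_*F$. It therefore suffices to prove the formula for $F'$. We do so in $\CH_*(Y)$ itself, and for this we are free to extend $\Lambda$.

 Let $k_1$ be an algebraic closure of $k(\lambda)$, with $\lambda$ a variable. Apply \ref{ula} (3) to $k[[\pi]]\to k_1[[\pi]]$ and to the automorphism $\pi\mapsto\lambda\pi$. We find that $F'_{k_1}$ is isomorphic to its pullback under $x\mapsto\lambda x$. Restrict this isomorphism to $x=1$. It shows that each cohomology sheaf $\mc{H}$ of $F'$ becomes, over the geometric generic point of $\PP^1$, the pullback of a sheaf $\G$ on $Y$.

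 The automorphism group of $\G$ does not change under extension of $k$. By Galois descent and spreading out, there are a dense open $U\subset\PP^1$, a finite group $G$ acting on $\G$, and a $G$-torsor over $U$ such that $\mc{H}|_{U\times Y}$ is the corresponding twist of $\G$. Extend $\Lambda$ to a splitting field for $G$, and filter $\G$ by the powers of the radical of $\Lambda[G]$. The graded pieces are sums of sheaves $V\otimes\G_V$, where $V$ is a simple representation and $G$ acts trivially on $\G_V$. Their twists are external products. The complement of $U\times Y$ consists of finitely many copies of $Y$. Hence the class of $F'$ in the Grothendieck group is a linear combination of external products $\mc{A}\boxtimes\mc{B}$.

 By \cite[Thm 2.2]{S4}, $\CC$ commutes with external products, so $c(\mc{A}\boxtimes\mc{B})=c(\mc{A})\times c(\mc{B})$. Its pushforward is $\deg c_0(\mc{A})\cdot c(\mc{B})$. By the Grothendieck--Ogg--Shafarevich formula, this equals $\chi(\PP^1,\mc{A})\,c(\mc{B})=c(\mr{R}f_*(\mc{A}\boxtimes\mc{B}))$.
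\end{proof}

\subsection{Proof of Theorem B (2)}
It suffices to show that the projection $f\colon\PP^m\times Y\to Y$ is good. Let $\mb{T}\subset\PP^m$ be the open torus. By induction on $m$ and additivity, we may assume that $F$ is extended by zero from $\mb{T}\times Y$.

Let $\Pi$ be the closure of $\mb{T}$ under the immersion $(x_j/x_i)_{i<j}\colon\mb{T}\to\prod_{i<j}\PP^1$. At any point of $\Pi$, the relation ``$x_j/x_i$ is regular'' on the indices is total and transitive. So there is an $i$ for which all $x_j/x_i$ are regular at that point. Thus the inclusion of $\mb{T}$ in $\PP^m$ extends to $\Pi$, and we get $g\colon\Pi\times Y\to\PP^m\times Y$.

Both $g$ and $fg$ are composites of a closed immersion and projections as in the lemma, so they are good. Let $F'$ be the extension by zero of $F|_{\mb{T}\times Y}$ to $\Pi\times Y$. Then $F=\mr{R}g_*F'$, and
\[
 f_*c(F)=f_*g_*c(F')=c(\mr{R}(fg)_*F')=c(\mr{R}f_*F).
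\]
\qed

\subsection{}
\label{optimal}
It remains to prove Theorem B (3). If $m$ divides $e$, the class $c_i$ modulo $m$ has the three properties below. The converse applies to any candidate, whether or not it comes from the characteristic cycle.

\begin{prop*}
 Let $i\geq1$ and $m\geq0$. Suppose that for all smooth quasi-projective $k$-schemes $X$ we are given homomorphisms $c'\colon\mr{K}_0D^{\mr b}_{\mr c}(X,\Lambda)\to\CH_i(X)/m$ such that:
 \begin{enumerate}
  \item $c'$ commutes with proper pushforward;
  \item $c'$ commutes with restriction to open subschemes;
  \item $c'(F)=r\,c_{\dim X-i}(T_X)\cap[X]$ if $X$ is connected and $F$ is locally constant of rank $r$.
 \end{enumerate}
 Then $m$ divides $e$.
\end{prop*}
\begin{proof}
 Pulling back to $X\times\mb{A}^{i-1}$ and using $\CH_i(X\times\mb{A}^{i-1})\cong\CH_1(X)$, we may assume that $i=1$. On a curve, $c'$ is then the generic rank. The map $x\mapsto x^p$ of $\PP^1$ has degree $p$ and sends $\Lambda$ to $\Lambda$. Hence $m$ divides $p-1$, and we may assume that $p>2$.

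 Let $\mc{L}$ be the Artin--Schreier sheaf of the function $xy^{p-1}$ on $\mb{A}^2$. It has rank $1$ over $\Lambda(\mu_p)$ and rank $e$ over $\Lambda$. Let $j\colon\mb{A}^2\to\PP^2$ be the inclusion, with complement $L_\infty$, and put $F:=[j_!\mc{L}]-e\,[j_!\Lambda]$.

 For $a\in\mb{A}^2(k)$, let $g\colon X_a\to\PP^2$ be the blowup at $a$, and let $f\colon X_a\to\PP^1$ be the projection from $a$. By (2) and (3), $c'(g^*F)=\nu_a[L_\infty]$ for some $\nu_a\in\mb{Z}/m$. Since $F$ has rank $0$ at $a$, we have $\mr{R}g_*g^*F=F$. So $\nu_a$ is the degree of $c'(F)$, and it does not depend on $a$.

 Pushing forward by $f$, we see that $\nu_a$ is also the Euler characteristic of $F$ on the generic line through $a$. This is $-e$ times the Swan conductor at infinity of the rank one sheaf on that line. For $a=(0,0)$, the line is $x=\lambda y$, the function is $\lambda y^p$, and the conductor is $1$. For $a=(1,0)$, the line is $x=1+\lambda y$, the function is $y^{p-1}+\lambda y^p$, and the conductor is $p-1$. Thus $m$ divides $e(p-2)$. Since it also divides $p-1$, it divides $e$.
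\end{proof}

\end{document}
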